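\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[The variation of the maximal function in high dimensions]{The variation constant of the centered maximal operator\\ grows like $\sqrt d\,\log d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 26B30, 46E35.}
\keywords{Maximal operator, bounded variation, dependence on the dimension.}

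\begin{abstract}
Let $M$ be the centered Hardy--Littlewood maximal operator over Euclidean balls in $\R^d$. We prove that $\Var(Mf)\le C\sqrt d\log(2d)\Var(f)$ for every $f\in BV(\R^d)$, with an absolute constant $C$. Carneiro and Weigt showed that the indicator of a ball produces this rate of growth, so the order is optimal. This determines the dependence on the dimension in the endpoint Sobolev inequality of Haj\l asz and Onninen. One ingredient is a dimension-free stability estimate for functions whose gradient nearly lies in a cone.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Kinnunen \cite{Ki} discovered that the centered Hardy--Littlewood maximal operator
\[
Mf(x)\coloneqq\sup_{r>0}A_r|f|(x),\qquad\text{where}\qquad A_rg(x)\coloneqq\frac1{|B(x,r)|}\int_{B(x,r)}g,
\]
preserves $W^{1,p}(\R^d)$ for $p>1$. Haj\l asz and Onninen \cite{HO} asked whether the bound for the gradient survives at $p=1$. Writing $\Var(f)\coloneqq|Df|(\R^d)$, the corresponding inequality for functions of bounded variation is
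\begin{equation}\label{HOineq}
\Var(Mf)\le C_d\Var(f),\qquad f\in BV(\R^d),
\end{equation}
and we let $C_d$ denote its best constant. On the line, the uncentered operator was treated by Tanaka \cite{Ta} and by Aldaz and P\'erez L\'azaro \cite{AP}, and \eqref{HOineq} is due to Kurka \cite{Ku}.

This inequality underlies the known results on the smoothing effect of $M$. Gonz\'alez-Riquelme and Kosz \cite{GK} start from Kurka's theorem in proving that $M$ turns the Devil's staircase into an absolutely continuous function. Lahti and Weigt \cite{LW} extended their result to $\R^d$, but had to assume that $Mf$ has locally bounded variation. That assumption has since been verified: a preprint of OpenAI \cite{OA} settles the question of Haj\l asz and Onninen in the plane, and Long \cite{Lo} adapted the argument to prove $C_d<\infty$ for every $d$, with an unspecified dependence on $d$.

It is now natural to ask the following.

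\begin{question}\label{Q1}
How fast does $C_d$ grow as $d\to\infty$?
\end{question}

\noindent For $p>1$ the gradient bound is dimension-free, by Kinnunen's argument and Stein's dimension-free maximal inequality, see \cite{SS}. Carneiro and Weigt \cite{CW}, who raised Question~\ref{Q1} for maximal operators of convolution type, found that the endpoint is different. They proved in \cite[Corollary~1.5]{CW} that, for the unit ball $B_1\subset\R^d$ and $d\ge2$,
\begin{equation}\label{lower}
\Var(M\mathbf 1_{B_1})\ge c\sqrt d\,\log d\;\Var(\mathbf 1_{B_1})
\end{equation}
with an absolute $c>0$. They also obtained upper bounds of this order for radial decreasing functions and for radial indicator functions. Our main result answers Question~\ref{Q1}.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $d\ge1$ and all $f\in BV(\R^d)$,
\[
\Var(Mf)\le C\sqrt d\,\log(2d)\Var(f).
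\]
Consequently, by \eqref{lower}, $C_d$ is comparable to $\sqrt d\log(2d)$.
\end{theorem}

\noindent Thus the indicator of a ball is extremal in \eqref{HOineq} up to an absolute factor. We say nothing about the exact value of $C_d$, and the conjecture that $C_1=1$ remains open.

The proof uses no earlier case of \eqref{HOineq}, but its general plan comes from \cite{OA} and \cite{Lo}. In that plan, the cancellation of $\nabla f$ is summed over all scales, a slowly changing random direction is attached to each point and scale, and the derivative in this direction is summed by telescoping. The observation that mass lying in a single small cap of a sphere is harmless, while two separate caps rarely occur, is also taken from there. We carry out these steps so that the first three cost only absolute constants and the last one is polynomially small. The remaining term is governed by two further facts. One octave of radii costs $\sqrt d$, provided that the vector field being averaged is a gradient (Lemma~\ref{octave}). Moreover, the part of $\nabla f$ that lies outside a cone can be removed by subtracting a gradient, with a dimension-free bound (Lemma~\ref{stability}).

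Section~\ref{S2} fixes the notation and reduces Theorem~\ref{main} to finitely many bands of radii. Section~\ref{S3} treats the model case of one octave. In Section~\ref{S4} we prove a one-sided estimate for one band and one direction. In Section~\ref{S5} we choose the directions and add up the bands.

\section{Preliminaries and main reduction}\label{S2}

The letter $C$ denotes absolute constants. We write $X\lesssim Y$ if $X\le(2d)^CY$. This notation is used only for terms that will eventually be negligible. As usual, $t_\pm\coloneqq\max\{\pm t,0\}$. We put
\[
\delta\coloneqq\frac1{100d},\qquad\Lambda\coloneqq C_0d,\qquad R_k\coloneqq\Lambda^k\quad(k\in\Z),
\]
where the absolute constant $C_0\ge2^{32}$ is fixed in the proof of Proposition~\ref{weights}. Note that $(1+20\delta)^d\le2$.

A \emph{weight} is a bounded Borel function $w\ge0$, and $w^{[\rho]}(z)\coloneqq\sup_{B(z,\rho)}w$. If $g\ge0$ and $\lambda$ is a probability measure on $B(0,\rho)$, then
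\begin{equation}\label{young}
\int w\,(\lambda*g)\le\int w^{[\rho]}g.
\end{equation}
We shall often use that two Sobolev functions have the same gradient almost everywhere on the set where they agree.

For $e\in\Sp$ let $V_e\coloneqq\{v\in\Sp;\,|v-e|\le\frac14\}$. The convex $1$-homogeneous functions
\[
\Gamma_e(\xi)\coloneqq\big(|\xi|-\tfrac{10}9\,e\cdot\xi\big)_+,\qquad N_e(\xi)\coloneqq\max_{v\in V_e}(v\cdot\xi)_-
\]
measure how far $\xi\in\R^d$ is from a narrow and from a wide cone around $e$, respectively.

\begin{lemma}\label{cones}
For every $\xi\in\R^d$ we have
\begin{enumerate}[label=(\alph*)]
\item\label{ca} $u\cdot\xi\ge\frac14|\xi|-\Gamma_e(\xi)$ whenever $|u-e|\le\frac12$;
\item\label{cb} $(e\cdot\xi)_-\le N_e(\xi)$ and $|\xi|\le C(e\cdot\xi)_++CN_e(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{ca}, use $u\cdot\xi\ge e\cdot\xi-\frac12|\xi|$ and $e\cdot\xi\ge\frac9{10}(|\xi|-\Gamma_e(\xi))$. For \ref{cb}, let $\xi^\perp$ be the component of $\xi$ orthogonal to $e$. Test the definition of $N_e$ with $v=e$ and, if $\xi^\perp\ne0$, with $v=e\cos\frac14-\xi^\perp|\xi^\perp|^{-1}\sin\frac14$.
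\end{proof}

Fix a real-valued $f\in C_c^\infty(\R^d)$, of arbitrary sign. Let $\chi_k$ be the uniform probability density on $B(0,R_k)$, and define
\[
f_k\coloneqq f*\chi_k*\chi_{k-1}*\cdots,\qquad G_k\coloneqq\nabla f_k,\qquad a_k\coloneqq\|G_k\|_1,\qquad U_k\coloneqq\max_{R_{k-2}\le r\le R_{k-1}}A_rf.
\]
Then $f_k\in C_c^\infty$ and $f_k\to f$ in $C^1$ as $k\to-\infty$. The sequence $a_k$ is nonincreasing and bounded by $\|\nabla f\|_1$. Each $U_k$ is Lipschitz and compactly supported. Write $G_k=|G_k|n_k$ with a Borel unit vector field $n_k$. For $j<k$ put $K_{j,k}\coloneqq\chi_{j+1}*\dots*\chi_k$. This is an even probability density supported in $B(0,2R_k)$, and $G_k=K_{j,k}*G_j$.

\begin{lemma}\label{cancel}
For $j<k$ we have
\[
\iint K_{j,k}(z-y)\,|n_j(z)-n_k(y)|^2\,|G_j(z)|\,dz\,dy=2(a_j-a_k).
\]
Moreover, $\sum_k\sum_{j<k}2^{j-k}(a_j-a_k)\le2\|\nabla f\|_1$.
\end{lemma}

\begin{proof}
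The identity follows from $|n_j(z)-n_k(y)|^2|G_j(z)|=2|G_j(z)|-2n_k(y)\cdot G_j(z)$. In the double sum, each difference $a_{i-1}-a_i$ appears with coefficient $\sum_{j<i\le k}2^{j-k}=2$.
\end{proof}

In what follows, $d\zeta$ is the normalized measure on $\Sp$. By the divergence theorem,
\begin{equation}\label{flux}
\nabla A_rg(x)=A_r\nabla g(x)=\frac dr\int_{\Sp}g(x+r\zeta)\,\zeta\,d\zeta.
\end{equation}

\begin{lemma}\label{osc}
For every weight $w$ and every $k$,
\[
\int w\Big(\frac{U_k-A_{R_{k-1}}f}{R_k}+|\nabla A_{R_{k-1}}f|\Big)\le C\sum_{j<k}2^{j-k}\int w^{[R_k]}|G_j|.
\]
\end{lemma}

\begin{proof}
Write $f=f_{k-3}+\sum_{j\le k-4}(f_j-f_{j+1})$. For the first term use \eqref{young} and the fact that $|\nabla A_rf_{k-3}|$ and $|\partial_rA_rf_{k-3}|$ are at most $A_r|G_{k-3}|$.

For $g=f_j-f_{j+1}$, integration along segments gives $|g|\le R_{j+1}\,\lambda*|G_j|$ with a probability measure $\lambda$ on $B(0,R_{j+1})$. The supremum of $A_r|g|$ over $r\in[R_{k-2},R_{k-1}]$ is at most $2\sum_rA_r|g|$, where $r$ runs over a geometric progression of ratio $1+\delta$ with at most $\Lambda^2$ terms. By this bound, \eqref{flux} and \eqref{young}, the contribution of $g$ is at most
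\[
C\Big(\frac{\Lambda^2R_{j+1}}{R_k}+\frac{dR_{j+1}}{R_{k-1}}\Big)\int w^{[R_k]}|G_j|\le C\Lambda^{j+3-k}\int w^{[R_k]}|G_j|.
\]
Finally, $\Lambda^{j+3-k}\le8\cdot2^{j-k}$.
\end{proof}

\begin{proposition}\label{reduction}
Theorem~\ref{main} follows if, for all $f\in C_c^\infty(\R^d)$ and all integers $k_0\le k_1$,
\begin{equation}\label{goal}
\Big\|\nabla\max_{k_0\le k\le k_1}U_k\Big\|_1\le C\sqrt d\,\log\Lambda\;\|\nabla f\|_1.
\end{equation}
\end{proposition}

\begin{proof}
Given $g\in BV(\R^d)$, approximate $|g|$ in $L^1$ by functions in $C_c^\infty$ whose variations tend to $\Var(|g|)\le\Var(g)$. The truncated maximal functions converge uniformly. Since the variation is lower semicontinuous, the bound in \eqref{goal} passes to $|g|$. As $k_0\to-\infty$ and $k_1\to\infty$, the truncated maximal functions increase to $Mg$. This function is locally integrable, because $g\in L^p$ for some $p>1$. Apply lower semicontinuity once more, and note that $\log\Lambda\le C\log(2d)$.
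\end{proof}

\section{Toy model: one octave of radii}\label{S3}

If $g\ge0$ is concentrated near a point, then $\sup_{1\le r\le2}A_rg$ has $L^1$ norm of order $d\,\|g\|_1$. Gradients behave better, because only their radial component affects the dependence on $r$.

\begin{lemma}\label{octave}
Let $s>0$, let $E$ be a Borel set, and let $g\in W^{1,1}(E+B(0,3s))$. Then
\[
\int_E\sup\big\{|\nabla A_rg(y)|;\ s\le r\le2s,\ |y-x|\le\delta s\big\}\,dx\le C\sqrt d\int_{E+B(0,3s)}|\nabla g|.
\]
\end{lemma}

\begin{proof}
We may assume that $s=1$ and that $g$ is smooth. By \eqref{flux},
\[
\partial_r\big(r\nabla A_rg(y)\big)=d\int_{\Sp}\big(\zeta\cdot\nabla g(y+r\zeta)\big)\,\zeta\,d\zeta.
\]
Hence, for $1\le r\le2$,
\[
|\nabla A_rg(y)|\le A_1|\nabla g|(y)+\frac d{\mathcal H^{d-1}(\Sp)}\int_{1\le|z-y|\le2}\frac{|(z-y)\cdot\nabla g(z)|}{|z-y|^d}\,dz.
\]
Let $|y-x|\le\delta$. In the last integral we have $|z-x|^{d-1}\le2|z-y|^{d-1}$, and the unit vectors in the directions $z-x$ and $z-y$ differ by at most $2\delta$. The right-hand side is therefore at most
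\[
2A_{1+\delta}|\nabla g|(x)+2d\int_{1-\delta}^{2+\delta}\int_{\Sp}\big(|\zeta\cdot\nabla g|+2\delta|\nabla g|\big)(x+t\zeta)\,d\zeta\,dt.
\]
Integrate in $x\in E$ and use $\int_{\Sp}|\zeta\cdot\xi|\,d\zeta\le|\xi|/\sqrt d$.
\end{proof}

Each $U_k$ involves about $\log\Lambda$ octaves, so Lemma~\ref{octave} proves \eqref{goal} when $k_0=k_1$. The rest of the paper shows that infinitely many bands cost no more than one.

\section{One band and one direction}\label{S4}

Fix $e\in\Sp$ and abbreviate $V_e,\Gamma_e,N_e$ to $V,\Gamma,N$. The next result bounds the failure of $U_k$ to increase in the directions of $V$. The part of $\nabla f$ that lies in the narrow cone does not appear on the right-hand side.

\begin{proposition}\label{band}
For every weight $w$ and every $k$,
\[
\int w\,N(\nabla U_k)\le C\sqrt d\,\log\Lambda\sum_{j<k}2^{j-k}\int w^{[R_k]}\,\Gamma(G_j).
\]
\end{proposition}

We start with the stability estimate. For $\rho>0$ consider the convex set
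\[
L_\rho\coloneqq\big\{x;\ 2|e\cdot x|+\tfrac1{10}|x^\perp|<\rho\big\},\qquad\text{which satisfies}\qquad B(0,\rho/3)\subset L_\rho\subset B(0,10\rho).
\]

\begin{lemma}\label{stability}
Let $g\in C_c^\infty(\R^d)$ and $\rho,\epsilon>0$. There is $\tilde g\in W^{1,2}(L_\rho)$ such that
\[
\int_{L_\rho}|\nabla\tilde g|\le6\int_{L_\rho}\Gamma(\nabla g)\qquad\text{and}\qquad\|N(\nabla g-\nabla\tilde g)\|_{L^2(L_\rho)}\le\epsilon.
\]
\end{lemma}

\begin{proof}
We first move the problem to a torus. With $t=e\cdot x$, put
\[
\Theta(x)\coloneqq\operatorname{sgn}(t)\big(|t|-(\rho-\tfrac1{10}|x^\perp|-|t|)_+\big)_+.
\]
This Lipschitz function vanishes on $L_\rho$ and equals $t$ outside a bounded set. Almost everywhere outside $L_\rho$ it satisfies $\partial_e\Theta\ge1$ and $|(\nabla\Theta)^\perp|\le\frac1{10}$. So, for $K$ large, $\Gamma(\nabla g+K\nabla\Theta)=0$ outside $L_\rho$. Regard $\varphi\coloneqq g+K(\Theta-t)$ as a function on a flat torus whose fundamental cube contains $L_\rho$ and the support of $\varphi$. Then $q\coloneqq Ke+\nabla\varphi$ equals $\nabla g$ on $L_\rho$, and $\int\Gamma(q)=\int_{L_\rho}\Gamma(\nabla g)$. Unmarked integrals in this proof are over the torus.

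Let $\mathcal C\coloneqq\{\xi;\,e\cdot\xi\ge\frac12|\xi|\}$ and $J(\xi)\coloneqq\frac\lambda2\dist(\xi,\mathcal C)^2$, where $\lambda>0$. We claim that
\begin{equation}\label{functional}
\psi\longmapsto\int\tfrac12(\psi-\varphi)^2+J(Ke+\nabla\psi)
\end{equation}
has a minimizer $\psi$ in $W^{1,2}$, and that $p\coloneqq Ke+\nabla\psi$ satisfies
\begin{equation}\label{bernstein}
\int\Gamma(p)\le\int\Gamma(q).
\end{equation}
The argument is a classical computation of Bernstein type. Replace $J$ by $J_s\coloneqq J*\eta_s+s|\cdot|^2$, where $\eta_s$ is an even mollifier. The corresponding minimizer $\psi_s$ lies in $W^{2,2}$ and solves $\psi_s-\varphi=\dv DJ_s(p_s)$, where $p_s=Ke+\nabla\psi_s$. Periodic $W^{1,2}$ vector fields satisfy $\int\dv X\dv Y=\int\sum_{i,j}\partial_iX_j\,\partial_jY_i$. So, if $F$ is smooth and convex with bounded Hessian, then
\begin{align*}
\int F(p_s)-F(q)&\le\int DF(p_s)\cdot\nabla(\psi_s-\varphi)=-\int\dv DF(p_s)\,\dv DJ_s(p_s)\\
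&=-\int\operatorname{tr}\big(D^2F(p_s)\,D^2\psi_s\,D^2J_s(p_s)\,D^2\psi_s\big)\le0.
\end{align*}
The choice $F=|\cdot|^2$ shows that $\psi_s$ is bounded in $W^{1,2}$ as $s\to0$. By approximation we may also take $F=\Gamma$. Since $J_s\ge J$ and $J_s\to J$, any weak limit $\psi$ minimizes \eqref{functional}. It satisfies \eqref{bernstein} by lower semicontinuity.

Put $\sigma\coloneqq DJ(p)$, so that $\psi-\varphi=\dv\sigma$. Let $\Delta_yh\coloneqq h(\cdot+y)-h$. Since $J$ is convex and $DJ$ is $\lambda$-Lipschitz,
\[
\lambda^{-1}\int|\Delta_y\sigma|^2\le\int\Delta_y\sigma\cdot\Delta_yp=-\int\Delta_y(\psi-\varphi)\,\Delta_y\psi=O(|y|^2).
\]
Hence $\sigma\in W^{1,2}$, and $\dv\sigma=0$ almost everywhere on $\{\sigma=0\}=\{p\in\mathcal C\}$. On this set we therefore have $\psi=\varphi$ and $p=q$ almost everywhere.

On the complementary set $Z$ we have $\Gamma(p)\ge\frac49|p|$, so $\int_Z|p|\le\frac94\int\Gamma(q)$ by \eqref{bernstein}. Also $\int_Z(p-q)=\int\nabla(\psi-\varphi)=0$, which gives
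\[
\int_Z|q|\le\int\Gamma(q)+\frac{10}9\int_Ze\cdot p\le\frac72\int\Gamma(q).
\]
Thus $\tilde g\coloneqq\varphi-\psi$ satisfies the first bound. On $L_\rho$ we have $\nabla g-\nabla\tilde g=p$. Moreover $N(p)\le\dist(p,\mathcal C)$, because $N$ is $1$-Lipschitz and vanishes on $\mathcal C$. Testing \eqref{functional} with the zero function gives $\lambda\int\dist(p,\mathcal C)^2\le\int\varphi^2$. The second bound follows for large $\lambda$.
\end{proof}

Together with Lemma~\ref{octave}, this yields the main term of Proposition~\ref{band}. Define
\[
\mathcal Ng(x)\coloneqq\sup\big\{N(\nabla A_rg(y));\ 1\le r\le\Lambda,\ |y-x|\le\delta\big\}.
\]

\begin{lemma}\label{coarse}
For $g\in C_c^\infty(\R^d)$ and every weight $w$,
\[
\int w\,\mathcal Ng\le C\sqrt d\,\log\Lambda\int w^{[\Lambda^2]}\,\Gamma(\nabla g).
\]
\end{lemma}

\begin{proof}
Let $L\coloneqq L_\rho$ with $\rho=9\Lambda/\delta$, and $L'\coloneqq(1-\delta)L$. Then $|L|\le2|L'|$, the diameter of $L$ is less than $\Lambda^2$, and $L'+B(0,3\Lambda)\subset L$ by convexity. Take $\tilde g$ from Lemma~\ref{stability}. For $x\in L'$ and $r,y$ as in the definition of $\mathcal Ng(x)$, Jensen's inequality gives
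\[
N(\nabla A_rg(y))\le\epsilon|B_1|^{-1/2}+|\nabla A_r\tilde g(y)|.
\]
Apply Lemma~\ref{octave} to $\tilde g$ with $s=1,2,4,\dots$ up to $\Lambda$, and let $\epsilon\to0$. We obtain
\[
\int_{L'}\mathcal Ng\le C\sqrt d\,\log\Lambda\int_L\Gamma(\nabla g).
\]
The same holds with $c+L'$ and $c+L$, for every $c\in\R^d$. Multiply by $|L'|^{-1}\sup_{c+L}w$ and integrate in $c$.
\end{proof}

We shall apply Lemma~\ref{coarse} only to a mollification of $f$, since cancellation at very small scales must not be charged to every band. To return to $f$, we show that a maximal function which decreases over a short step usually decreases about as much over the preceding step.

Let $0<\rho<\rho'\le(1+\delta)\rho$, let $g\in C_c^\infty(\R^d)$, and put $U\coloneqq\max_{\rho\le r\le\rho'}A_rg$. Define $P_\ell g(x)$ as the supremum of the positive part of
\begin{equation}\label{defect}
\big(U(y)-U(y+bv)\big)-\big(U(y-av)-U(y)\big)_+
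\end{equation}
over all $v\in V$, $0<b\le a$ and $y$ such that $y-av$ and $y+bv$ lie in $\overline B(x,\ell)$.

\begin{lemma}\label{fine}
For $0<\ell\le\delta\rho$ and every weight $w$,
\[
\int w\,P_\ell g\lesssim\ell\,(\ell/\rho)^{1/8}\int w^{[2\rho]}\,\Gamma(\nabla g).
\]
\end{lemma}

\begin{proof}
By scaling, let $\rho=1$. Put $\theta\coloneqq\ell^{1/8}$, $\eta\coloneqq5\ell$, and
\[
d\nu\coloneqq\frac{|\nabla g|\,dz}{|B_1|},\qquad m(x)\coloneqq\frac1{|B_1|}\int_{B(x,1+10\delta)}\Gamma(\nabla g),\qquad S(x,r)\coloneqq\big\{z;\,\big||z-x|-r\big|\le\eta\big\}.
\]
Fix $x$ and admissible $v,a,b,y$ for which the value $H$ of \eqref{defect} is positive. Choose $r\in[1,\rho']$ with $U(y)=A_rg(y)$. Every ball over which we average below has its center in $\overline B(x,\ell)$, and its radius lies in $[1,\rho']$ and within $3\ell$ of $r$. Such a ball contains $B(x,r-\eta)$ and is contained in $B(x,r-\eta)\cup S(x,r)\subset B(x,1+10\delta)$.

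By Lemma~\ref{cones}\ref{ca},
\[
0<H\le-\int_0^bA_r(\partial_vg)(y+tv)\,dt\le br^{-d}\big(m(x)-\tfrac14\nu(B(x,r-\eta))\big).
\]
Therefore
\begin{equation}\label{trivial}
H\le bm(x)\le\ell m(x)\qquad\text{and}\qquad\nu(B(x,r-\eta))\le4m(x).
\end{equation}
If $\theta>(100\sqrt d)^{-1}$, the first bound already proves the lemma. From now on we assume that $\theta\le(100\sqrt d)^{-1}$.

For $T>0$ let $X_T$ be the set of points $x$ for which some $r\in[1,\rho']$ satisfies $\nu(B(x,r-\eta))\le T$ together with one of the following conditions, where $S=S(x,r)$.
\begin{enumerate}[label=(\roman*)]
\item\label{split} For some $i\in\{1,\dots,d\}$ and $c\in\R$, both $\nu(S\cap\{z_i\le c\})$ and $\nu(S\cap\{z_i\ge c+\theta\})$ are at least $\theta T$.
\item\label{edge} The radius $r$ is within $\eta$ of $1$ or of $\rho'$, and $\nu(S)\ge\theta T$.
\end{enumerate}
The lemma is a consequence of two claims.

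\smallskip\noindent{\bf Claim 1.} If $4m(x)\le T<8m(x)$ and $x\notin X_T$, then $P_\ell g(x)\lesssim\theta\ell\,m(x)$.

\smallskip\noindent{\bf Claim 2.} The set $X_T$ is covered by $5d$ closed sets. For each of them there is a coordinate direction such that every segment of length $\delta$ in this direction meets the set in length $\lesssim\ell^{1/2}$.

\smallskip Indeed, let $m'$ be defined like $m$, with the radius $1+11\delta$. If a segment of length $\delta$ contains a point where $m>T/8$, then $m'>T/8$ on the whole segment. Cutting lines into such segments, we get from Claim 2 that
\[
\int_{X_T\cap\{m>T/8\}}w\lesssim\ell^{1/2}\int_{\{m'>T/8\}}w^{[2\delta]}.
\]
Multiply by $\ell T$ and sum over $T\in2^{\Z}$. By Claim 1 and \eqref{trivial}, we obtain $\int wP_\ell g\lesssim\theta\ell\int w^{[2\delta]}m'$, and \eqref{young} gives the assertion.

\smallskip\noindent{\bf Proof of Claim 1.} Keep $v,a,b,y,r,H$ as above. If $\beta_+\ge\beta_-\ge0$ and $\beta_++\beta_-=1$, then
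\begin{equation}\label{combination}
\tfrac12H\le\beta_+\big(U(y)-U(y+bv)\big)+\beta_-\big(U(y)-U(y-av)\big).
\end{equation}

Suppose first that $\nu(S)\le2d\theta T$. With $\beta_+=a/(a+b)$, the right-hand side of \eqref{combination} is at most
\[
\frac{ab}{a+b}\Big(\frac1a\int_{-a}^0-\frac1b\int_0^b\Big)A_r(\partial_vg)(y+tv)\,dt.
\]
The contribution of $B(x,r-\eta)$ cancels, and what remains is at most $2\ell\nu(S)\lesssim\theta\ell m(x)$.

Now suppose that $\nu(S)>2d\theta T$. Since \ref{edge} fails, $r$ is farther than $\eta$ from $1$ and from $\rho'$. Choose $c_i$ with $\nu(S\cap\{z_i\le c_i\})=\theta T$. Since \ref{split} fails, the cube $Q\coloneqq\prod_i[c_i,c_i+\theta]$ satisfies $\nu(S\setminus Q)\le2d\theta T$. Pick $z_0\in S\cap Q$, put $n\coloneqq(z_0-y)/|z_0-y|$, and define
\[
Y(\zeta)\coloneqq v-(v\cdot n)\zeta+(v\cdot\zeta)n-(n\cdot\zeta)v.
\]
Then $Y(n)=0$ and $|Y(\zeta)|\le3|\zeta-n|$. Let $\kappa\coloneqq100\sqrt d\,\theta\ell\le\ell$. By \eqref{trivial} we may assume that $b>\kappa$. Put $\sigma_+\coloneqq b-\kappa$ and $\sigma_-\coloneqq-a-\kappa$. For $\sigma=\sigma_\pm$ and $0\le t\le1$, consider the ball $B_t^\sigma$ with center $y_t$ and radius $r_t$, where
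\[
y_t\coloneqq y+t(\kappa+\sigma)v,\qquad r_t\coloneqq r-t\sigma(v\cdot n),\qquad\zeta_t(z)\coloneqq\frac{z-y_t}{r_t}.
\]
At $t=1$ the centers are $y+bv$ and $y-av$. The last two terms of $Y$ generate rotations, which preserve averages over balls. Hence
\[
\frac d{dt}A_{r_t}g(y_t)=\frac1{|B_t^\sigma|}\int_{B_t^\sigma}\nabla g\cdot\big(\kappa v+\sigma Y(\zeta_t)\big).
\]
Take $\beta_+=(a+\kappa)/(a+b)$, so that $\beta_+\sigma_++\beta_-\sigma_-=0$. By \eqref{combination},
\[
\tfrac12H\le-\sum_\pm\beta_\pm\int_0^1\frac1{|B_t^{\sigma_\pm}|}\int_{B_t^{\sigma_\pm}}\nabla g\cdot\big(\kappa v+\sigma_\pm Y(\zeta_t)\big)\,dz\,dt.
\]
We split the inner integral into three parts.

On $B(x,r-\eta)$, the field $r_t^{-d}Y(\zeta_t)$ differs from its value at $t=0$ by at most $Cd\ell$. The values at $t=0$ cancel in the sum over $\pm$. So this part contributes at most $C(\kappa+d\ell^2)T$.

On $S\cap Q$ we have $|\zeta_t-n|\le\sqrt d\,\theta+11\ell\le2\sqrt d\,\theta$, and so $|\sigma Y(\zeta_t)|\le\kappa/4$. By Lemma~\ref{cones}\ref{ca}, this part contributes at most $\kappa m(x)$, however large $\nu(S\cap Q)$ may be.

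The set $S\setminus Q$ contributes at most $C\ell d\theta T$. Altogether, $H\lesssim\theta\ell m(x)$.

\smallskip\noindent{\bf Proof of Claim 2.} Consider first the points satisfying \ref{split} for a given $i$. Let $x_s\coloneqq x_0+se_i$, where $e_i$ is the $i$-th coordinate vector, and let $\nu_0$ be the restriction of $\nu$ to $B(x_0,2)$. For $0<t\le\|\nu_0\|$ put
\[
\Psi_t(s)\coloneqq\sup\Big\{\int\big(s^2-|z-x_s|^2\big)\,d\nu'(z);\ 0\le\nu'\le\nu_0,\ \|\nu'\|=t\Big\}.
\]
This is a variant of the distance to a measure from \cite{CCM}. The integrand is affine in $s$, so $\Psi_t$ is convex and $4t$-Lipschitz on $\R$.

Suppose that $s\in[0,\delta]$ and that $x_s$ satisfies \ref{split}. Choose a multiple $t\le2T$ of $\theta T/2$ such that $u\coloneqq t-\nu(B(x_s,r-\eta))$ lies in $[\theta T/2,\theta T]$. Form two competitors by adding to $\nu|_{B(x_s,r-\eta)}$ a mass $u$ taken from one or the other of the two sets in \ref{split}. Both are within $4r\eta u\le5\eta u$ of the supremum at $s$, and their slopes differ by at least $2\theta u$. With $\sigma\coloneqq10\eta/\theta$ it follows that
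\[
\Psi_t(s+\sigma)+\Psi_t(s-\sigma)-2\Psi_t(s)\ge2\sigma\theta u-10\eta u\ge5\eta\theta T.
\]
The left-hand side is nonnegative for all $s$, and its integral over $\R$ is at most $16\sigma^2T$. There are at most $4/\theta$ choices of $t$. So the points $s$ in question have measure at most $C\eta/\theta^4\le C\ell^{1/2}$.

Next let $x$ satisfy \ref{edge}, and let $r_0\in\{1,\rho'\}$ be the nearby endpoint. Then $\nu(B(x,r_0-2\eta))\le T$. Moreover, for some $i$ and some sign, the set
\[
\big\{z;\ \big||z-x|-r_0\big|\le2\eta,\ \pm(z-x)_i\ge0.9/\sqrt d\,\big\}
\]
has $\nu$-measure at least $\theta T/(2d)$. These conditions define $4d$ closed sets. Fix one of them, say with the sign $+$, and let $x_s$ be as before. For $z$ in the half-space $\Pi\coloneqq\{(z-x_0)_i\ge0.9/\sqrt d\}$, the function $|z-x_s|^2$ decreases on $[0,2\delta]$ at a rate of at least $1/\sqrt d$. Hence
\[
\Phi(s)\coloneqq\min\big\{2T,\ \nu\big(\Pi\cap B(x_s,r_0-2\eta)\big)\big\}
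\]
is nondecreasing on $[0,2\delta]$. Put $\sigma\coloneqq10\sqrt d\,\eta\le\delta$. If $s\in[0,\delta]$ and $x_s$ lies in our set, then $\Phi(s+\sigma)-\Phi(s)\ge\theta T/(2d)$. The integral of this difference over $[0,\delta]$ is at most $2T\sigma$. So these points $s$ have measure at most $4d\sigma/\theta\lesssim\ell^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{band}]
By scaling we may take $k=2$, so that the radii range over $[1,\Lambda]$. Let $\ell_0\coloneqq\Lambda^{-i_0}$, where the integer $i_0\ge1$ is chosen at the end. Constants in $\lesssim$ do not depend on $i_0$. Split $[1,\Lambda]$ into $\lesssim1$ intervals $[\rho,\rho']$ with $\rho'\le(1+\delta)\rho$. For one such interval put
\[
U\coloneqq\max_{\rho\le r\le\rho'}A_rf,\qquad U^{(j)}\coloneqq\max_{\rho\le r\le\rho'}A_rf_j,\qquad m_j(x)\coloneqq\frac1{|B(0,\rho)|}\int_{B(x,(1+10\delta)\rho)}\Gamma(G_j).
\]

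We first compare $U$ with translates of $U^{(J)}$. Let $R_J\le\delta/20$, and put
\[
\kappa_J\coloneqq5\sum_{j\le J}R_j\le6R_J,\qquad E_J\coloneqq5\sum_{j\le J}R_j\,m_{j-1}.
\]
For $v\in V$ and $|y-x|\le\delta$, we claim that
\begin{equation}\label{sandwich}
U^{(J)}(y-\kappa_Jv)-E_J(x)\le U(y)\le U^{(J)}(y+\kappa_Jv)+E_J(x).
\end{equation}
Indeed, if $|z|\le R_j$, then Lemma~\ref{cones}\ref{ca} applies to $u=v+z/(5R_j)$. For $j\le J$ and $r\in[\rho,\rho']$ it gives
\[
A_rf_{j-1}(y+\kappa_{j-1}v)\le A_rf_{j-1}(y+\kappa_jv+z)+5R_jm_{j-1}(x).
\]
Averaging in $z$ turns the first term on the right into $A_rf_j(y+\kappa_jv)$. Summing over $j\le J$ and maximizing in $r$ proves the right half of \eqref{sandwich}. The left half is proved in the same way, moving in the direction $-u$.

Fix $x$ and $v\in V$. For $\ell\in\{\ell_0,\ell_0/2,\ell_0/4,\dots\}$ put
\[
\phi_\ell\coloneqq U(x-\ell v)-U(x),\qquad\phi'_\ell\coloneqq U(x-2\ell v)-U(x-\ell v),
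\]
and let $J=J(\ell)$ be the largest integer with $R_J\le\ell^2$. By \eqref{sandwich}, with $y=x-(\ell-\kappa_J)v$,
\begin{align}
\phi_\ell&\le U^{(J)}(y)-U^{(J)}\big(y+(\ell-2\kappa_J)v\big)+2E_J(x),\label{step}\\
\phi'_\ell&\ge U^{(J)}\big(y-(\ell+2\kappa_J)v\big)-U^{(J)}(y)-2E_J(x).\notag
\end{align}
Hence $\phi_\ell\le(\phi'_\ell)_++D_\ell(x)$, where $D_\ell\coloneqq P_{3\ell}f_J+4E_J$. Considering the two possible signs of $\phi'_\ell$, we deduce that
\[
\frac{\phi_\ell}\ell\le\frac{(\phi_\ell+\phi'_\ell)_+}{2\ell}+\frac{D_\ell(x)}\ell.
\]
For $\ell<\ell_0$ we have $\phi_\ell+\phi'_\ell=\phi_{2\ell}$, so this inequality can be iterated. For $\ell=\ell_0$ we have $J=-2i_0$, and \eqref{step} gives $\phi_{\ell_0}\le\ell_0\,\mathcal Nf_{-2i_0}(x)+D_{\ell_0}(x)$. None of these bounds depends on $v$. Letting $\ell\to0$, we find that
\begin{equation}\label{pointwise}
N(\nabla U)\le\mathcal Nf_{-2i_0}+\sum_\ell\frac{D_\ell}\ell\qquad\text{wherever $U$ is differentiable.}
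\end{equation}

By Lemma~\ref{fine} and \eqref{young}, summing geometric series in $\ell$,
\begin{align*}
\sum_\ell\frac1\ell\int wD_\ell&\lesssim\sum_\ell\Big(\ell^{1/8}\int w^{[\Lambda^2]}\,\Gamma(G_{J(\ell)})+\sum_{R_j\le\ell^2}\frac{R_j}\ell\int w^{[\Lambda^2]}\,\Gamma(G_j)\Big)\\
&\lesssim\sum_{j\le-2i_0}\Lambda^{j/16}\int w^{[\Lambda^2]}\,\Gamma(G_j).
\end{align*}
At almost every point, $\nabla U_2$ is the gradient of one of the functions $U$. The first term in \eqref{pointwise} is common to all of them and is estimated by Lemma~\ref{coarse}. Therefore
\[
\int w\,N(\nabla U_2)\le C\sqrt d\,\log\Lambda\int w^{[\Lambda^2]}\,\Gamma(G_{-2i_0})+(2d)^{C}\sum_{j\le-2i_0}\Lambda^{j/16}\int w^{[\Lambda^2]}\,\Gamma(G_j).
\]
For $j\le-2i_0$ we have $\Lambda^{j/16}\le\Lambda^{-i_0/16}2^j$. Choose the absolute constant $i_0$ so that $(2d)^C\le\Lambda^{i_0/16}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S5}

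Fix $k_0\le k_1$. We need directions which follow $\nabla f$ closely enough for Proposition~\ref{band} to be summed in $k$, but which seldom change. Let $\mathcal E$ be a finite $\frac1{100}$-net in $\Sp$. A \emph{label} is a pair $\tau=(b,e)$ with an integer $k_0-1\le b\le k_1$ and $e=e_\tau\in\mathcal E$. The index $b$ records the scale at which the direction $e$ was adopted.

\begin{proposition}\label{weights}
If $C_0$ is large enough, there are Lipschitz functions $\pi_k(\cdot,\tau)\ge0$, $k_0\le k\le k_1$, with $\sum_\tau\pi_k(\cdot,\tau)=1$ and the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{wa} For $\tau=(b,e)$, the function $\pi_k(\cdot,\tau)$ vanishes if $k>b$, and is nondecreasing in $k$ for $k\le b$. There is one label with $\pi_{k_1}(\cdot,\tau)\equiv1$.
\item\label{wb} Put $\omega_k(z)\coloneqq R_k\sum_\tau\Lip\big(\pi_k(\cdot,\tau);\overline B(z,2R_k)\big)$. Put also $\beta_k\coloneqq\sum_e\pi_k(\cdot,(k,e))$ for $k<k_1$, and $\beta_{k_1}\coloneqq0$. Then
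\[
\sum_{k=k_0}^{k_1}\sum_{j<k}2^{j-k}\int\Big(\sum_\tau\pi_k(\cdot,\tau)\,\Gamma_{e_\tau}(G_j)+(\omega_k+\beta_k)|G_j|\Big)\le C\|\nabla f\|_1.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $C$ does not depend on $C_0$. For unit vectors $e,n,n'$ define $h(e,n)\coloneqq\frac14(|e-n|-\frac1{10})_+^2\in[0,1]$. Then
\begin{equation}\label{hprop}
h(e,n)\le2h(e,n')+\tfrac12|n-n'|^2\qquad\text{and}\qquad\Gamma_e(n)\le Ch(e,n).
\end{equation}
Let $\psi_k$ be the restriction of $\chi_k$ to $B(0,(1-\delta)R_k)$. Since $2R_{k-1}\le\delta R_k$, we have $\psi_k\le K_{j,k}$ for all $j<k$. Choose $0\le\phi_k\le\psi_k$ which equals $\chi_k$ on $B(0,(1-3\delta)R_k)$, vanishes outside $B(0,(1-2\delta)R_k)$, and has Lipschitz constant $\chi_k(0)/(\delta R_k)$. Then $\frac12\le\int\phi_k\le1$. Let $\hat n_k(y)\in\mathcal E$ be a Borel choice with $|\hat n_k-n_k|\le\frac1{100}$.

At each point $z$ we run a Markov chain on the labels, with $k$ decreasing, and let $\pi_k(z,\cdot)$ be its law. It starts from a fixed label $(k_1,e_0)$. In passing from $k$ to $k-1$, a label $\tau$ is replaced by $(k-1,e')$ with probability
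\[
\int\phi_k(z-y)\,h(e_\tau,n_k(y))\,\mathbf 1_{\{\hat n_k(y)=e'\}}\,dy,
\]
and is kept otherwise. This defines $\pi_k$ for $k\ge k_0-1$, and \ref{wa} is clear. Put
\[
c_k(z)\coloneqq\sum_\tau\pi_k(z,\tau)\int\psi_k(z-y)\,h(e_\tau,n_k(y))\,dy,
\]
so that $\beta_{k-1}\le c_k\le1$. For $j<k$ and $k_0\le k\le k_1$, define
\[
H_{k,j}\coloneqq\int\sum_\tau\pi_k(\cdot,\tau)\,h(e_\tau,n_j)\,|G_j|,\qquad I_{k,j}\coloneqq\int c_k|G_j|,\qquad W_{k,j}\coloneqq\int\omega_k|G_j|.
\]
Let $\mathbf H,\mathbf I,\mathbf W$ be the sums of these quantities against $2^{j-k}$. Note that $\mathbf I<\infty$. By \eqref{hprop}, assertion \ref{wb} follows from $\mathbf H+\mathbf I+\mathbf W\le C\|\nabla f\|_1$. For large $C_0$ this bound is a consequence of the three inequalities
\begin{equation}\label{three}
\mathbf W\le\frac C{\delta\Lambda}\,\mathbf I,\qquad\mathbf I\le2\mathbf H+C\|\nabla f\|_1,\qquad\mathbf H\le C\mathbf W+C\|\nabla f\|_1,
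\end{equation}
because $\delta\Lambda=C_0/100$.

To prove the first one, fix $z$ and $k$. Put $D\coloneqq\overline B(z,2R_k)$ and $l_i\coloneqq\sum_\tau\Lip(\pi_i(\cdot,\tau);D)$. For $i>k$ we have $\Lip(\phi_i(\cdot-y);D)\le\psi_i(z-y)/(\delta R_i)$. So the Lipschitz constants on $D$ of the transition probabilities out of $\tau$, in the passage from $i$ to $i-1$, add up to at most
\[
\frac2{\delta R_i}\int\psi_i(z-y)\,h(e_\tau,n_i(y))\,dy\le\frac2{\delta R_i}.
\]
We now use the product rule for Lipschitz constants, and bound each supremum over $D$ by the value at $z$ plus $2R_k$ times the Lipschitz constant. This gives
\[
l_{i-1}\le\Big(1+\frac{8R_k}{\delta R_i}\Big)l_i+\frac{2c_i(z)}{\delta R_i}.
\]
Since $l_{k_1}=0$, we get $\omega_k\le C\delta^{-1}\sum_{i>k}\Lambda^{k-i}c_i$. The first inequality in \eqref{three} follows from $\sum_{k<i}(2/\Lambda)^{i-k}\le4/\Lambda$.

By \eqref{hprop}, the bound $\psi_k\le K_{j,k}$ and Lemma~\ref{cancel}, we have $I_{k,j}\le2H_{k,j}+a_j-a_k$. This gives the second inequality.

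For the third one we use that
\begin{equation}\label{move}
\sum_\tau|\pi_k(z,\tau)-\pi_k(y,\tau)|\le2\omega_k(z)\qquad\text{if }|z-y|\le2R_k.
\end{equation}
Let $j<k-1$. Insert $1=\int K_{j,k-1}(z-y)\,dy$ into $H_{k,j}$, and replace $\pi_k(z,\cdot)$ and $n_j(z)$ by $\pi_k(y,\cdot)$ and $n_{k-1}(y)$ with the aid of \eqref{move} and \eqref{hprop}. The function $K_{j,k-1}*|G_j|-|G_{k-1}|$ is nonnegative and has integral $a_j-a_{k-1}$. So Lemma~\ref{cancel} yields
\[
H_{k,j}\le2H_{k,k-1}+3(a_j-a_{k-1})+2W_{k,j}.
\]
It remains to bound $\sum_kH_{k,k-1}$, which we do with a potential. Put $\gamma(e,\xi)\coloneqq|\xi|-e\cdot\xi$, so that $\gamma(e,G_j)=\frac12|e-n_j|^2|G_j|$, and let
\[
\Phi_k\coloneqq\int\sum_\tau\pi_k(\cdot,\tau)\,\gamma(e_\tau,G_k),\qquad\Phi'_k\coloneqq\int\sum_\tau\pi_k(\cdot,\tau)\,\gamma(e_\tau,G_{k-1}).
\]
We have $\chi_k*\gamma(e,G_{k-1})=\gamma(e,G_k)+\chi_k*|G_{k-1}|-|G_k|$. By \eqref{move}, it follows that
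\[
\Phi'_k\le\Phi_k+a_{k-1}-a_k+4W_{k,k-1}.
\]
If $h(e,n_k(y))>0$, then $|e-n_k(y)|\ge\frac1{10}$, and so every unit vector $n$ satisfies
\[
|\hat n_k(y)-n|^2-|e-n|^2\le3|n-n_k(y)|^2-\tfrac1{250}.
\]
Take $n=n_{k-1}(z)$. The definition of the chain and Lemma~\ref{cancel} then give
\[
\Phi_{k-1}-\Phi'_k\le3(a_{k-1}-a_k)-\tfrac1{500}\Sigma_k,
\]
where
\[
\Sigma_k\coloneqq\iint\sum_\tau\pi_k(z,\tau)\,\phi_k(z-y)\,h(e_\tau,n_k(y))\,|G_{k-1}(z)|\,dy\,dz.
\]
Finally, $\frac12H_{k,k-1}\le2\Sigma_k+a_{k-1}-a_k$, by \eqref{hprop} and Lemma~\ref{cancel}. Combining these estimates,
\[
H_{k,k-1}\le C\big(\Phi_k-\Phi_{k-1}+a_{k-1}-a_k+W_{k,k-1}\big).
\]
Sum over $k$ and use $0\le\Phi_k\le2\|\nabla f\|_1$. This completes the proof of \eqref{three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We verify \eqref{goal}. Let $U\coloneqq\max_{k_0\le k\le k_1}U_k$, and let $k(x)$ be the largest index with $U(x)=U_{k(x)}(x)$. By Lemma~\ref{cones}\ref{cb}, for almost every $x$,
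\begin{equation}\label{start}
|\nabla U(x)|\le C\sum_\tau\pi_{k(x)}(x,\tau)\big(\partial_{e_\tau}U(x)\big)_++C\mathcal R(x),
\end{equation}
where $\mathcal R\coloneqq\sum_k\sum_\tau\pi_k(\cdot,\tau)N_{e_\tau}(\nabla U_k)$. Note that
\[
\sum_\tau\big(\pi_k(\cdot,\tau)^{[R_k]}-\pi_k(\cdot,\tau)\big)\le\omega_k\qquad\text{and}\qquad\Gamma_e(\xi)\le3|\xi|.
\]
So Proposition~\ref{band}, applied with $w=\pi_k(\cdot,\tau)$, and Proposition~\ref{weights} give
\begin{equation}\label{error}
\int\mathcal R\le C\sqrt d\,\log\Lambda\;\|\nabla f\|_1.
\end{equation}

Fix a label $\tau=(b,e)$ with $b\ge k_0$. For $k_0\le k\le b$ write $p_k\coloneqq\pi_k(\cdot,\tau)$ and $F_k\coloneqq\max\{U_k,\dots,U_b\}$. Set also $p_{k_0-1}\coloneqq0$ and $F_{b+1}\coloneqq A_{R_{b-1}}f$. Since $F_{k+1}\ge A_{R_{k-1}}f$ and $F_k=\max\{U_k,F_{k+1}\}$, we have
\begin{equation}\label{increment}
0\le F_k-F_{k+1}\le U_k-A_{R_{k-1}}f.
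\end{equation}
If $i\le k(x)\le b$, then $F_i(x)=U(x)$. Moreover, $p_i\ge p_{i-1}$, and $(\partial_eF_i)_-\le\sum_{k=i}^bN_e(\nabla U_k)$ almost everywhere. Hence, for almost every $x$,
\begin{align*}
\pi_{k(x)}(x,\tau)(\partial_eU)_+&\le\sum_{i=k_0}^b(p_i-p_{i-1})(\partial_eF_i)_+\\
&\le p_b\,\partial_eF_{b+1}+\sum_{k=k_0}^bp_k\,\partial_e(F_k-F_{k+1})+\sum_{k=k_0}^bp_kN_e(\nabla U_k).
\end{align*}
Integrate in $x$, integrating by parts in the middle sum. Then use \eqref{increment} and sum over $\tau$. The integral of the sum in \eqref{start} is thus at most
\[
\|\nabla f\|_1+\sum_k\int\beta_k|\nabla A_{R_{k-1}}f|+\sum_k\int\Big(\sum_\tau|\nabla\pi_k(\cdot,\tau)|\Big)\big(U_k-A_{R_{k-1}}f\big)+\int\mathcal R,
\]
where the first term accounts for the initial label. Apply Lemma~\ref{osc} with $w=\beta_k$ and with $w=R_k\sum_\tau|\nabla\pi_k(\cdot,\tau)|$, the latter set to zero where it is undefined. In both cases $w^{[R_k]}\le\beta_k+\omega_k$. By Proposition~\ref{weights}, the two middle terms are at most $C\|\nabla f\|_1$. Together with \eqref{error}, this proves \eqref{goal}.
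\end{proof}

Lahti and Weigt \cite[Theorem~1.2]{LW} proved that $Mf\in W^{1,1}_{\rm loc}$ under three assumptions on $f\ge0$ of bounded variation: $Mf\in BV_{\rm loc}$, $Df$ has no jump part, and $f$ has a non-concave blow-up at almost every point for the Cantor part of $Df$. The last two are vacuous for Sobolev functions, and they also cover the staircases of \cite{GK}. Combining their result with Theorem~\ref{main}, we obtain the Sobolev form of our estimate.

\begin{corollary}
Let $f\in W^{1,1}(\R^d)$ or, more generally, let $f\in BV(\R^d)$ be such that $|f|$ satisfies the last two assumptions above. Then $Mf\in W^{1,1}_{\rm loc}(\R^d)$ and
\[
\|\nabla Mf\|_1\le C\sqrt d\,\log(2d)\Var(f).
\]
The order $\sqrt d\log(2d)$ is optimal already for $f\in C_c^\infty(\R^d)$.
\end{corollary}

\noindent For the last assertion, mollify $\mathbf 1_{B_1}$. The maximal functions converge in $L^2$, so \eqref{lower} persists by lower semicontinuity of the variation.

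\end{document}
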